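\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\hhat{\hat{h}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Gal{\operatorname{Gal}}

\begin{document}

\title[Zilber--Pink for curves and quadratic polynomials]{Zilber--Pink for curves and the orbits of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

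\begin{abstract}
Let $f_c(z)=z^2+c$, where $c$ is an algebraic integer and $f_c$ is not postcritically finite (PCF). We prove the dynamical Zilber--Pink conjecture for curves under $(f_c,\ldots,f_c)$: a curve in $\A^N$ over $\Qbar$ that lies in no proper preperiodic subvariety has only finitely many points on preperiodic subvarieties of codimension two. The same holds for a class of polynomials in every prime power degree. The new difficulty comes from collisions $f^n(a)=f^n(b)$, which do not produce points of small height. We show that collisions have large Galois orbits because they are wildly ramified, and we count them at an archimedean place. We deduce a Mordell--Lang theorem for grand orbits, and a Zilber--Pink theorem that includes PCF parameters as well as orbits.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a polynomial of degree $d\geq2$ with algebraic coefficients; the main examples are $f_c(z)=z^2+c$. Write $a\sim b$ if the forward orbits of $a$ and $b$ meet. This article is about the number of such relations that can hold at a single point of an algebraic curve.

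Let $\Phi=(f,\ldots,f)$ act on $\A^N$, and call an irreducible subvariety {\bf preperiodic} if its forward orbit under $\Phi$ is finite. We begin from the dynamical Manin--Mumford theorem of Ghioca, Nguyen, and Ye.

\begin{theorem}\cite{GNY}\label{MM}
Assume that $f$ is not conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. An irreducible curve in $\A^2$ with infinitely many preperiodic points is preperiodic.
\end{theorem}

\noindent
Uniform versions appear in \cite{JY}. The counterpart in parameter space, for pairs of postcritically finite (PCF) maps $f_c$, was proved in \cite{GKNY}. DeMarco and Mavraki \cite{DM} extended it to all dimensions and derived uniform bounds.

These theorems are modeled on the conjectures of Manin--Mumford and Andr\'e--Oort. Both are contained in the Zilber--Pink conjecture, which concerns special subvarieties of every dimension and not only special points. For curves in a torus it is a theorem of Maurin \cite{Maurin}, following Bombieri, Masser, and Zannier \cite{BMZ}. The first cases for products of modular curves are in \cite{HP}.

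In dynamics, Ghioca and Nguyen \cite{GN1,GN2} proved a Zilber--Pink statement for the intersections of a curve with \emph{periodic} subvarieties. These detect relations such as $f^n(a)=b$, which on a curve typically force $a$ to have small canonical height. The analogues of torsion cosets, however, are the \emph{preperiodic} subvarieties, and they also detect the {\bf collisions} $f^n(a)=f^n(b)$. A collision does not make any height small, so arithmetic equidistribution does not apply to it. Our first result is the full analogue of Maurin's theorem.

\begin{theorem}\label{quadratic}
Let $f=f_c$, where $c$ is an algebraic integer and $f_c$ is not PCF. Let $C\subset\A^N$ be an irreducible curve over $\Qbar$ that is contained in no proper preperiodic subvariety. Then only finitely many points of $C$ lie on preperiodic subvarieties of codimension at least $2$.
\end{theorem}

\noindent
For instance, take $f(z)=z^2+1$ and such a curve in $\A^4$. Only finitely many of its points satisfy
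$$f^i(x_1)=f^j(x_2)\quad\text{and}\quad f^k(x_3)=f^l(x_4)$$
for some $i,j,k,l\geq0$. To our knowledge, no statement of this kind for arbitrary curves was known for a polynomial that does not come from an algebraic group.

The proof applies more widely. We call $f(z)=z^d+a_{d-1}z^{d-1}+\cdots+a_0\in\Qbar[z]$ {\bf admissible} if $d$ is a power of a prime $p$ and
\begin{enumerate}
\item[(F)] for some place $v$ above $p$, we have $|a_0|_v\leq1$ and $|a_j|_v<1$ for $0<j<d$; and
\item[(E)] for some embedding $\Qbar\hookrightarrow\C$, all critical points of $f$ escape to infinity.
\end{enumerate}

\begin{theorem}\label{main}
The conclusion of Theorem \ref{quadratic} holds for every admissible polynomial.
\end{theorem}

If $d$ is a prime power and $c$ is an algebraic integer, then $z^d+c$ is either PCF or admissible. Indeed, if (E) fails, the critical orbit is bounded at every place, so it has canonical height zero and is finite. Thus Theorem \ref{main} implies Theorem \ref{quadratic}. Other examples are $z^d+p\,g(z)+c$, where $g\in\Z[z]$ has degree less than $d$ and $c$ is an integer that is large in terms of $g$.

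As in the classical setting, Zilber--Pink implies Mordell--Lang. The {\bf grand orbit} of $\alpha$ is the set $\{a: a\sim\alpha\}$.

\begin{theorem}\label{ML}
Let $f$ be admissible, and let $\Gamma$ be the union of its preperiodic points and the grand orbits of finitely many algebraic numbers. An irreducible curve in $\A^2$ with infinitely many points in $\Gamma\times\Gamma$ is vertical, horizontal, or preperiodic.
\end{theorem}

\noindent
Schmidt \cite{Schmidt} treated small orbits for general polynomials, and the grand orbit of a point that escapes at a finite place of good reduction prime to $d$. Theorem \ref{ML} places no condition on the points. For related problems in which orbits must hit a prescribed target, see \cite{GS}.

We can also include PCF parameters. As in \cite{DM}, a subvariety of $\A^r$ is {\bf special} if it is defined by equations that identify two coordinates or set a coordinate equal to a PCF parameter of $z^2+c$. A special subvariety of $\A^r\times\A^N$ is the product of one of these with a preperiodic subvariety of $\A^N$.

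\begin{theorem}\label{mixed}
Let $f$ be admissible, and let $C\subset\A^r\times\A^N$ be an irreducible curve over $\Qbar$ that is contained in no proper special subvariety. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
\end{theorem}

The proof of Theorem \ref{main} plays two places against each other. At the place in (F), the ramification of a collision is so large that its Galois orbit fills a positive proportion of the solutions of $f^n(x)=f^n(y)$ on $C$. At the place in (E), the Julia set is a Cantor set, and we show that two equations of this type share only $o(d^n)$ solutions.

\begin{remark}
We do not prove the conjecture for all polynomials, for subvarieties of higher dimension, or for families of maps. In particular, Theorem \ref{main} does not apply when $f$ itself is PCF. Condition (F) is used only in Proposition \ref{Galois}.
\end{remark}

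\begin{question}
Does Proposition \ref{curve} hold for polynomials that do not satisfy {\rm(F)}?
\end{question}

\bigskip\noindent{\bf Outline.} Section \ref{ramification} bounds the degrees and heights of collisions. Section \ref{Julia} shows that independent functions pull back the equilibrium measure to mutually singular measures. In Section \ref{limits} we describe the limits of Galois orbits. Theorem \ref{main} is proved in Section \ref{proof}, and Theorems \ref{ML} and \ref{mixed} in Section \ref{applications}.

\section{Collisions have large Galois orbits}\label{ramification}

From now on $f$ is admissible, and $\Qbar$ is embedded in $\C$ as in (E). We fix a number field $K$ over which $f$ is defined. We write $A\lesssim B$ for an inequality up to a constant that depends only on $f$, $K$, and the curve and functions under discussion, and $A\asymp B$ if also $B\lesssim A$. Two numbers $a,b$ {\bf collide at level $n$} if $n$ is the least integer with $f^n(a)=f^n(b)$.

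\subsection{Wild ramification}
The next estimate is related to the computation of ramification at Misiurewicz parameters by Benedetto and Goksel \cite{BG}. For other uses of condition (F), see \cite{Xie:Frobenius}.

\begin{prop}\label{Galois}
If $a,b\in\Qbar$ collide at level $n$, then $[K(a,b):K]\gtrsim d^n$.
\end{prop}

\begin{proof}
We may assume $n\geq1$. We work in $\overline{K}_v$ and bound the ramification index of $K_v(a,b)/K_v$ from below. It suffices to find an element of the value group of $K_v(a,b)$ whose logarithm is nonzero and of size $\lesssim d^{-n}$.

Let $\varepsilon<1$ be an upper bound for $|p|$ and for the $|a_j|$ with $0<j<d$. For $x,y\in\overline K_v$, put
$$R=\max(1,|x|,|y|),\qquad \delta(x,y)=|x-y|/R\leq1.$$
Then $\max(1,|f(x)|,|f(y)|)=R^d$. Since $d$ is a power of $p$, we also have
$$|f(y)-f(x)-(y-x)^d|\leq\varepsilon\,|y-x|\,R^{d-1}.$$
Writing $\delta=\delta(x,y)$, we get
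\begin{equation}\label{contraction}
\delta(f(x),f(y))=\delta^d\ \text{ if }\delta^{d-1}>\varepsilon,\qquad
\delta(f(x),f(y))\leq\varepsilon\delta\ \text{ otherwise}.
\end{equation}
It follows that for each $\eta>0$ there is a constant $B(\eta)$ such that, for all $k\geq0$,
\begin{equation}\label{backward}
\eta\leq\delta(f^k(x),f^k(y))<1\quad\Longrightarrow\quad 0<-\log\delta(x,y)\leq B(\eta)\,d^{-k}.
\end{equation}
Indeed, $\delta$ does not increase along the orbit, and the value $1$ is preserved. The second case of \eqref{contraction} occurs in at most $\log\eta/\log\varepsilon$ of the $k$ steps, and these are the last ones. Each earlier step raises $\delta$ to the power $d$.

Put $a'=f^{n-1}(a)$ and $b'=f^{n-1}(b)$. Then $0<\delta(a',b')<1$ by \eqref{contraction}. Fix a small $\eta$, to be chosen below. If $\delta(a',b')\geq\eta$, then \eqref{backward} finishes the proof.

Suppose that $\delta(a',b')<\eta$. Expanding $f(b')-f(a')=0$ in powers of $b'-a'$ gives $|f'(a')|\leq\eta\max(1,|a'|)^{d-1}$. Hence some critical point $\gamma$ satisfies
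$$|a'-\gamma|\leq\eta'\max(1,|a'|),\qquad \eta'=(\eta/|d|)^{1/(d-1)}.$$
We take $\eta$ so small that $\eta'<1$. If $|\gamma|>1$, then $|a'|=|\gamma|$, so $\log|a|=d^{1-n}\log|\gamma|$ and we are done.

Suppose that $|\gamma|\leq1$. The reduction of $f$ permutes every finite extension of the residue field and has derivative zero. By Hensel's lemma, the residue class of $\gamma$ contains a periodic point $z_\gamma$ that is unramified over $K_v$. By (E), $z_\gamma\neq\gamma$. We take $\eta$ so small that $\eta'<|\gamma-z_\gamma|$ for all such $\gamma$. Then $\delta(a',z_\gamma)=|\gamma-z_\gamma|\in(0,1)$. Let $z$ be the periodic point with $f^{n-1}(z)=z_\gamma$. By \eqref{backward}, $0<-\log\delta(a,z)\lesssim d^{-n}$. Since $z$ is unramified, $\delta(a,z)$ lies in the value group of $K_v(a)$.
\end{proof}

\subsection{Collisions on a curve}
Let $X$ be a smooth projective geometrically irreducible curve over $K$. We say that $x_1,\ldots,x_N\in K(X)$ are {\bf independent} if the image of $(x_1,\ldots,x_N)$ lies in no proper preperiodic subvariety of $\A^N$. Some of the $x_i$ may be constant.

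We will use the following observation several times. If $\pi:\A^N\to\A^N$ is a finite morphism that commutes with an iterate of $\Phi$, then an irreducible subvariety $Y$ is preperiodic if and only if $\pi(Y)$ is. In particular, independent functions stay independent when each is composed with a nonconstant polynomial that commutes with an iterate of $f$. Independent functions satisfy no identity $f^m(x_i)=f^n(x_j)$ with $i\neq j$, and none of them is a preperiodic constant.

\begin{prop}\label{curve}
Let $x,y\in K(X)$ be independent. If $t\in X(\Qbar)$ and $x(t),y(t)$ collide at level $n$, then $[K(t):K]\asymp d^n$. The set of all such $t$, over all levels, has bounded height.
\end{prop}

\begin{proof}
The conjugates of $t$ are zeros of the nonzero function
$$F_n=f^n(x)-f^n(y),$$
whose degree is $\lesssim d^n$. Together with Proposition \ref{Galois}, this gives the first claim.

Choose a nonconstant $u\in K(X)$ such that $x$ and $y$ are integral over $K[u]$, and discard its poles. Let $Q_n\in K[u]$ be the norm of $F_n$. For each place $w$ of $K$ there is a constant $B_w\geq1$, equal to $1$ for almost all $w$, such that $|F_n|_w\leq B_w^{d^n}$ wherever $|u|_w\leq1$. So the Mahler measure of $Q_n$ at $w$ is at most $B_w^{d^n\deg u}$. Summing over $w$ and using the product formula, we find that the heights of the roots of $Q_n$ have sum $\lesssim d^n$. The root $u(t)$ has $\gtrsim d^n$ conjugates over $K$, so its height is bounded.
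\end{proof}

\section{Inhomogeneity of the Julia set}\label{Julia}

Let $J\subset\C$ be the Julia set of $f$ and $G$ its escape rate. Let $\mu=\frac1{2\pi}\Delta G$ be the equilibrium measure, and let $\varphi$ be the B\"ottcher coordinate at infinity. By (E), $J=\{G=0\}$ is a Cantor set on which $f$ is expanding, and its Hausdorff dimension is less than $2$ \cite{Sullivan}. The measure $\mu$ has support $J$ and has no atoms.

We study local symmetries of $J$ by magnification, following Levin \cite{Levin} and Dujardin, Favre, and Gauthier \cite{DFG}. The passage from approximate to exact symmetries is inspired by a stability theorem for self-similar sets \cite{EKM}.

\subsection{Magnification}
There is $\rho>0$ such that all inverse branches of all iterates of $f$ are univalent on every disc $B(w,\rho)$ with $w\in J$. For $z\in J$ and small $r$, let $\ell(z,r)$ be the least $\ell\geq0$ with $r\,|(f^{\ell+1})'(z)|>\rho/16$. By Koebe's theorems, the maps
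$$\psi_{z,r}(\zeta)=f^{\ell(z,r)}(z+r\zeta),\qquad|\zeta|<4,$$
are univalent and form a normal family, all of whose limits are univalent. The set $\psi_{z,r}^{-1}(J)$ is the magnification $(J-z)/r$ of $J$ in this disc. This has two consequences.

\begin{enumerate}
\item[(J1)] For each $\epsilon\in(0,1)$, the ratio $\mu(B(w,\epsilon r))/\mu(B(z,2r))$ is bounded away from $0$, for $z\in J$, $w\in J\cap B(z,r)$, and small $r$.
\item[(J2)] There is an integer $A\geq1$ such that, for every $\tau>0$, a finite sequence in $J$ with steps of size at most $\tau$ has diameter less than $A\tau$.
\end{enumerate}
Property (J1) holds because $f$ multiplies $\mu$ by $d$ wherever it is injective. If (J2) failed, magnification would give sequences in $J$ with a definite diameter and arbitrarily small steps, and their limit would be a nontrivial continuum in $J$.

By (J2) and the Lebesgue density theorem, $J$ meets every regular real-analytic arc in a set of length zero. Property (J2) also rules out small approximate translations.

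\begin{lemma}\label{translation}
Let $z\in J$, let $h$ be holomorphic on $B(z,R)$, and put $\tau=|h(z)-z|$. Assume that $|h'-1|\leq1/(100A)$, that $10A\tau\leq R$, and that $\dist(h(w),J)\leq\tau/10$ for all $w\in J\cap B(z,10A\tau)$. Then $h(z)=z$.
\end{lemma}

\begin{proof}
Suppose that $\tau>0$. Put $z_0=z$, and let $z_{j+1}\in J$ be a point nearest to $h(z_j)$. As long as $z_j\in B(z,10A\tau)$, the step $z_{j+1}-z_j$ differs from $h(z)-z$ by at most $\tau/5$. So this continues for $2A$ steps. The steps have size at most $6\tau/5$, while $|z_{2A}-z|\geq8A\tau/5$. This contradicts (J2).
\end{proof}

\begin{prop}\label{symmetry}
Let $\sigma$ be univalent on an open subset of $\C$. If $\mu$ and $\sigma^*\mu$ are not mutually singular, then $\sigma$ sends infinitely many periodic points of $f$ to preperiodic points.
\end{prop}

\begin{proof}
Put $J'=\sigma^{-1}(J)$ and $E=J\cap J'$. We first show that $J=J'$ near some point of $J$.

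Some nonzero measure is bounded by both $\mu$ and $\sigma^*\mu$. It is carried by $E$ and has no atoms. So uncountably many $z\in E$ are $\mu$-density points of $E$ whose images are $\mu$-density points of $\sigma(E)$. By (J1), each such point satisfies
\begin{equation}\label{density}
\sup\{\dist(w,E): w\in(J\cup J')\cap B(z,r)\}=o(r)\qquad(r\to0).
\end{equation}
Hence there are $r_0>0$ and an uncountable set $E_0$ of such points at which the supremum is at most $r/(200A)$ for all $r\leq r_0$. Fix a point $z_0\in E_0$ that is not isolated in $E_0$.

Put $\psi_r=\psi_{z_0,r}$, and put
$$\chi_r(\zeta)=f^{\ell}(\sigma(z_0+r\zeta)),\qquad\text{where }\ell=\ell(\sigma(z_0),|\sigma'(z_0)|r).$$
Along a sequence $r\to0$, these maps converge on $|\zeta|<2$ to univalent maps $\psi$ and $\chi$. The sets $\psi_r^{-1}(J)$ and $\chi_r^{-1}(J)$ are the magnifications of $J$ and $J'$ at $z_0$. So \eqref{density} gives $\psi^{-1}(J)=\chi^{-1}(J)$.

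The maps $\psi_r^{-1}\circ\psi\circ\chi^{-1}\circ\chi_r$ are defined on the unit disc for small $r$ and converge to the identity. Returning to the original coordinate, we obtain holomorphic maps $h=h_r$ on $B(z_0,r/2)$ such that
$$h(w)\in J\iff w\in J',\qquad |h'-1|=o(1),\qquad|h(w)-w|=o(r).$$
Fix a small $r$ in the sequence. Let $z\in E_0\cap B(z_0,r/4)$ and $\tau=|h(z)-z|$. Every $w\in J\cap B(z,10A\tau)$ is within $\tau/20$ of a point of $E$, and $h$ sends that point into $J$. Thus $\dist(h(w),J)\leq\tau/10$, and Lemma \ref{translation} gives $h(z)=z$. These fixed points accumulate at $z_0$, so $h$ is the identity. Therefore $J=J'$ near $z_0$.

Now let $w\in J$ be a periodic point close to $z_0$; there are infinitely many. Let $g$ be the inverse branch of the first return map that fixes $w$. Choose a small disc $B$ centered at $w$, on which $J=J'$ and $g(B)\subset B$. Put
$$s_j=f^{\ell_j}\circ\sigma\circ g^j,\qquad \ell_j=\ell\big(\sigma(w),\operatorname{diam}\sigma(g^j(B))\big).$$
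Then $\ell_j\to\infty$ and $s_j^{-1}(J)=J\cap B$, and a subsequence of the $s_j$ converges on $B$ to a univalent map. Take two distant terms $s_j,s_k$ of this subsequence with $\ell_j\neq\ell_k$. Near $w$, the map $s_k^{-1}\circ s_j$ preserves $J$ and is close to the identity. It fixes $w$ by Lemma \ref{translation}. This says that $f^{\ell_j}(\sigma(w))=f^{\ell_k}(\sigma(w))$, so $\sigma(w)$ is preperiodic.
\end{proof}

\subsection{Independent functions}
For $x\in K(X)$, write $G_x=G\circ x$. Put $\mu_x=x^*\mu$ if $x$ is nonconstant, and $\mu_x=0$ otherwise. Given independent functions $x_1,\ldots,x_N$, let $\cJ\subset X(\C)$ be the union of the sets $x_i^{-1}(J)$ over the nonconstant $x_i$. It is compact and totally disconnected, has dimension less than $2$, and meets every regular real-analytic arc in a set of length zero.

\begin{theorem}\label{singular}
If $x_1,\ldots,x_N$ are independent, then the measures $\mu_{x_i}$ are pairwise mutually singular.
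\end{theorem}

\begin{proof}
Suppose that $\mu_{x_1}$ and $\mu_{x_2}$ are not mutually singular. Both functions are then nonconstant. Since the measures have no atoms, Proposition \ref{symmetry} applies to a univalent branch of $x_2\circ x_1^{-1}$. So the curve $(x_1,x_2)(X)$ has infinitely many preperiodic points. As $J$ is disconnected, Theorem \ref{MM} applies and shows that this curve is preperiodic. This contradicts independence.
\end{proof}

\begin{cor}\label{linear}
Let $x_1,\ldots,x_N$ be independent. If a real linear combination $\sum\kappa_iG_{x_i}$ is constant on a nonempty open set, then $\kappa_i=0$ for every nonconstant $x_i$.
\end{cor}

\begin{proof}
The sum is harmonic on the complement of $\cJ$ and the poles, which is connected and dense. By continuity, it is constant away from the poles. So $\sum\kappa_i\mu_{x_i}=0$, and Theorem \ref{singular} applies.
\end{proof}

\noindent
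Algebraic relations between B\"ottcher coordinates are also studied in \cite{Saleh}.

\section{Limits of Galois orbits}\label{limits}

Fix independent functions $x_1,\ldots,x_N\in K(X)$, which we call the coordinates. Fix also a sequence of distinct points $t_\nu\in X(\Qbar)$ that are not poles of the coordinates. Let $\lambda_\nu$ be the uniform probability measure on $\Gal(\Qbar/K)\cdot t_\nu$. After passing to a subsequence, $\lambda_\nu$ converges weakly to a probability measure $\lambda$ on $X(\C)$.

Let $\hhat$ be the canonical height of $f$. A coordinate $x$ is {\bf small} if $\hhat(x(t_\nu))\to0$. Two coordinates $x,y$ form a {\bf colliding pair} if $x(t_\nu)$ and $y(t_\nu)$ collide for every $\nu$.

\subsection{One relation}

\begin{lemma}\label{small}
If $x$ is small, then $\lambda\leq\mu_x$.
\end{lemma}

\begin{proof}
A constant coordinate has positive canonical height, so $x$ is nonconstant. By the equidistribution of small points \cite{BR,CL,FRL}, we have $x_*\lambda=\mu$. Hence $\lambda(S)\leq\mu(x(S))\leq\mu_x(S)$ for every Borel set $S$.
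\end{proof}

\begin{prop}\label{one}
Let $x,y$ be a colliding pair. Then $\lambda$ has no atoms, and
$$\lambda|_{\cJ}\lesssim\mu_x+\mu_y.$$
The support of $\lambda$ lies in the union of $\cJ$ and countably many real-analytic arcs and points. If $x$ or $y$ is a constant belonging to $J$, then $\lambda(\cJ)=1$.
\end{prop}

\begin{proof}
At least one of $x,y$ is nonconstant. Let $n=n_\nu$ be the level of the collision at $t_\nu$. Each $F_n$ has finitely many zeros, so $n_\nu\to\infty$. If $Z_n$ is the counting measure on the zeros of $F_n$, then Proposition \ref{curve} gives
\begin{equation}\label{proportion}
\lambda_\nu\lesssim d^{-n}Z_n.
\end{equation}
We examine $\lambda$ near a point $t\in X(\C)$, which may be a pole. There are three cases.

Suppose that neither $x(t)$ nor $y(t)$ is in $J$. For $k$ large, the function
\begin{equation}\label{U}
U=\varphi(f^k(x))\big/\varphi(f^k(y))
\end{equation}
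is meromorphic near $t$, and $\log|U|=d^k(G_x-G_y)$. It is nonconstant by Corollary \ref{linear}. At the zeros of $F_n$ near $t$, it is a root of unity of order dividing $d^{n-k}$. By \eqref{proportion}, $\lambda$ is bounded near $t$ by a multiple of the pullback under $U$ of Haar measure on the unit circle. This pullback is absolutely continuous with respect to length on finitely many analytic arcs. It has no atoms and gives no mass to $\cJ$.

Suppose that exactly one of $x(t),y(t)$ is in $J$. Then $G_x\neq G_y$ near $t$, so no $F_n$ vanishes there. This also proves the last assertion of the proposition.

Suppose that $t$ belongs to the compact set $S=x^{-1}(J)\cap y^{-1}(J)\subset\cJ$. Near $t$, the subharmonic functions $d^{-n}\log|F_n|$ are at most $u+O(d^{-n})$, where $u=\max(G_x,G_y)$. They converge to $u$ wherever $G_x\neq G_y$, which is almost everywhere by the first case. So they converge in $L^1_{\rm loc}$, and \eqref{proportion} gives $\lambda\lesssim\Delta u$ near $t$.

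It remains to bound $\Delta u$ on $S$. The functions $\max(u+\epsilon,G_x+G_y)$ are subharmonic and equal $u+\epsilon$ near $S$. They converge uniformly to $G_x+G_y$ as $\epsilon\to0$. By weak convergence of their Laplacians,
$$\Delta u(S')\leq\Delta(G_x+G_y)(S')=2\pi(\mu_x+\mu_y)(S')$$
for every compact $S'\subset S$.
\end{proof}

\subsection{Two collisions}
In the next proof we count lattice points on a curve by the method of Jarn\'\i k \cite{Jarnik}.

\begin{prop}\label{two}
There cannot be two disjoint colliding pairs, and there cannot be three coordinates that collide pairwise.
\end{prop}

\begin{proof}
Suppose otherwise. In either case, no coordinate belongs to all of the colliding pairs. By Theorem \ref{singular}, the measures $\mu_{x_i}$ are carried by disjoint Borel sets. Applying Proposition \ref{one} to each pair, we get $\lambda(\cJ)=0$. In particular, no constant coordinate in these pairs belongs to $J$.

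Take two of the pairs, $(x,y)$ and $(x',y')$, with $x'=x$ in the case of three coordinates. Choose a point of $\supp\lambda$ outside $\cJ$ and the poles. Near it, define $U$ by \eqref{U}, and define $V$ in the same way from $x',y'$, with the same $k$. Since $\lambda$ has no atoms, we may choose the point so that $dU$ and $dV$ do not vanish there. On a small disc $W$ around it we can write
$$U=e^{2\pi i\theta},\qquad V=e^{2\pi i g(\theta)},$$
where $\theta$ is a coordinate that is real at the center. The function $g$ is nonconstant and holomorphic near $\overline W$.

Let $n,n'$ be the levels of the two collisions at $t_\nu$, and put $q=d^{\max(n,n')}$. Proposition \ref{curve} gives $[K(t_\nu):K]\asymp q$. Since $\lambda(W)>0$, there are $\gtrsim q$ conjugates of $t_\nu$ in $W$, and $U^q=V^q=1$ at each of them. So $\gtrsim q$ points $\theta\in\frac1q\Z$ on the real diameter of $W$ satisfy $g(\theta)\in\frac1q\Z$.

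Cut the diameter into blocks of length $L/q$, with $L$ large and fixed. Then $\gtrsim q$ blocks contain three of these points, say $\theta_j=m_j/q$ for $j=1,2,3$. The second divided difference of $g$ at the three points is an integer multiple of
$$\frac{q}{(m_2-m_1)(m_3-m_1)(m_3-m_2)}.$$
It is also bounded independently of $q$, so it vanishes when $q$ is large. Thus $g''=O(1/q)$ on $\gtrsim q$ blocks. If $g''$ were not identically zero, this could happen on only $o(q)$ blocks.

Therefore $g$ is affine, with a nonzero rational slope $\kappa$. Taking absolute values, we find that
$$G_{x'}-G_{y'}-\kappa\,(G_x-G_y)$$
is constant on $W$. Every colliding pair contains a nonconstant coordinate. For disjoint pairs, this contradicts Corollary \ref{linear}. For three coordinates, $y,y'$ is also a colliding pair, so one of $y,y'$ is nonconstant and we reach the same contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

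\subsection{Preperiodic subvarieties}\label{structure}
Let $\cG$ be the semigroup of nonconstant polynomials that commute with some iterate of $f$. Since $f$ is not conjugate to $z^d$ or $\pm T_d$, the following two facts hold; see \cite{MS} and \cite[\S2]{GN1}.
\begin{itemize}
\item On an irreducible periodic subvariety of $\A^N$, some coordinates are periodic constants and the others are partitioned into chains. In a chain, each coordinate after the first is an element of $\cG$ applied to the preceding one. These equations define the subvariety.
\item There is a finite set $\cG_0\subset\cG$ such that every element of $\cG$ has the form $f^k\circ\gamma$ with $k\geq0$ and $\gamma\in\cG_0$.
\end{itemize}
For the second fact, recall that $\cG$ consists of the maps $\tilde f^k\circ L$, where $\tilde f$ is a fixed polynomial and $L$ runs over a finite group of linear maps.

Let $X$ be the smooth projective model of $C$, and enlarge $K$ so that $X$, its coordinate functions, and $\cG_0$ are defined over $K$. Suppose that infinitely many distinct points $t_\nu$ lie on preperiodic subvarieties of codimension at least $2$. We pass to subsequences freely.

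A suitable iterate $\Phi^n$ sends $t_\nu$ into a periodic subvariety of the same codimension, and we can take $f^n$ to commute with the polynomials that define it. An equation $x_j=g(x_i)$ of that subvariety then gives $x_j(t_\nu)\sim\gamma(x_i(t_\nu))$ for some $\gamma\in\cG_0$. In a chain of length three, we relate each of the first two coordinates to the third in this way. We may assume that the indices and the maps $\gamma$ do not depend on $\nu$. Replacing $x_i$ by $\gamma\circ x_i$ preserves independence. After renumbering, one of the following holds at every $t_\nu$:
\begin{enumerate}
\item[(a)] $x_1$ and $x_2$ are preperiodic;
\item[(b)] $x_1$ is preperiodic and $x_2\sim x_3$;
\item[(c)] $x_1\sim x_2$ and $x_3\sim x_4$;
\item[(d)] $x_1\sim x_2\sim x_3$.
\end{enumerate}

We may assume that $\lambda_\nu\to\lambda$, and that each $h_i=\hhat(x_i(t_\nu))$ converges in $[0,\infty]$. A relation $f^m(x_i)=f^n(x_j)$ at $t_\nu$ gives $d^mh_i=d^nh_j$. Suppose that $x_i\sim x_j$ at every $t_\nu$ and that $h_i/h_j$ stays away from $0$ and $\infty$. Then we may assume that $m-n$ is constant. Composing $x_i$ and $x_j$ with fixed iterates of $f$, we obtain a colliding pair. For three related coordinates we can do this simultaneously, by making their heights equal.

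\subsection{Bounded height}\label{bounded}
Suppose that the $t_\nu$ have bounded height. Then each $h_i$ has a finite limit, and a preperiodic coordinate is small. If two related coordinates are not small, they can be made into a colliding pair. Going through (a)--(d), we are in one of three situations.
\begin{itemize}
\item Two coordinates are small. Then Lemma \ref{small} contradicts Theorem \ref{singular}.
\item A coordinate $x$ is small, and two other coordinates $y,y'$ form a colliding pair. By Lemma \ref{small}, $\lambda\leq\mu_x$, so $\lambda$ is carried by $\cJ$. By Proposition \ref{one}, $\lambda\lesssim\mu_y+\mu_{y'}$. This again contradicts Theorem \ref{singular}.
\item There are two disjoint colliding pairs, or three coordinates that collide pairwise. This contradicts Proposition \ref{two}.
\end{itemize}

\subsection{Unbounded height}
Suppose that the height of $t_\nu$ tends to infinity. For nonconstant coordinates we then have $h_i\to\infty$ and $h_i/h_j\to\deg x_i/\deg x_j$. So (a) and (b) do not occur. Two nonconstant coordinates cannot be related at every $t_\nu$, since they would give a colliding pair, and collisions have bounded height by Proposition \ref{curve}. Two constant coordinates cannot be related, by independence. This excludes (d).

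In case (c), we are left with nonconstant coordinates $x,x'$ and constant coordinates $\alpha,\alpha'$ such that
\begin{equation}\label{forward}
f^m(x(t_\nu))=f^{m+k}(\alpha),\qquad f^{m'}(x'(t_\nu))=f^{m'+k'}(\alpha').
\end{equation}
Comparing heights shows that $k,k'\to\infty$ and that $k-k'$ is bounded. We may assume that $k-k'$ is constant, and we take $m,m'\geq0$ minimal. Apply Proposition \ref{Galois} to the pairs $x(t_\nu),f^k(\alpha)$ and $x'(t_\nu),f^{k'}(\alpha')$. Since the conjugates of $t_\nu$ also satisfy \eqref{forward}, we get
\begin{equation}\label{degrees}
d^m\asymp[K(t_\nu):K]\asymp d^{m'}.
\end{equation}

Suppose that $m$ and $m'$ are bounded, so that we may take them constant. Then the curve $(f^m\circ x,f^{m'}\circ x')(X)$ contains infinitely many points of a single forward orbit of $(f,f)$. Xie's dynamical Mordell--Lang theorem \cite{Xie:DML} says that, for a polynomial endomorphism of $\A^2$ over $\Qbar$, an irreducible curve with this property is periodic. This contradicts the independence of $x$ and $x'$.

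So $m,m'\to\infty$. The measures $d^{-m}(f^m)^*\delta_\beta$ converge to $\mu$, uniformly for $\beta\in J$ \cite{Lyubich}. If $\alpha\in J$, then \eqref{forward} and \eqref{degrees} therefore give $\lambda\lesssim\mu_x$. If $\alpha\notin J$, then $G_x=d^kG(\alpha)\to\infty$ on the conjugates of $t_\nu$, so $\lambda$ is carried by the poles of $x$. The same alternative holds for $x'$. The measures $\mu_x,\mu_{x'}$ are mutually singular and have no atoms. Hence $\alpha,\alpha'\notin J$, and $\lambda$ has an atom at a common pole $P$ of $x$ and $x'$.

Let $e,e'$ be the orders of these poles. Choose a local coordinate $\zeta$ at $P$ with $\varphi(x)=\zeta^{-e}$. Then
$$G_x=-e\log|\zeta|,\qquad G_{x'}=-e'\log|\zeta|+H(\zeta),$$
where $H$ is harmonic near $0$. The number of conjugates of $t_\nu$ near $P$ tends to infinity. By \eqref{forward}, they all lie on one circle $|\zeta|=r_\nu$, with $r_\nu\to0$, and $H$ takes the same value at all of them.

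If $H$ is nonconstant, write $H=H(0)+\operatorname{Re}(\beta\zeta^s)+\cdots$ with $\beta\neq0$. On a small circle its angular derivative has exactly $2s$ zeros, so $H$ takes each value there at most $2s$ times. Therefore $H$ is constant, and $e'G_x-eG_{x'}$ is constant near $P$. This contradicts Corollary \ref{linear} and completes the proof of Theorem \ref{main}. \qed

\section{Grand orbits and PCF parameters}\label{applications}

\begin{proof}[Proof of Theorem \ref{ML}]
Let $Z\subset\A^2$ be an irreducible curve with infinitely many points $(x,y)$ in $\Gamma\times\Gamma$. It is defined over $\Qbar$. Suppose that it is not vertical, horizontal, or preperiodic. We may assume that each of $x,y$ is either always preperiodic, or always in the grand orbit of one non-preperiodic number. By Theorem \ref{MM}, they are not both preperiodic.

By \S\ref{structure}, every proper preperiodic subvariety lies in a preperiodic hypersurface that involves at most two coordinates. So for non-preperiodic $\alpha$, the curve $Z\times\{\alpha\}$ lies in no proper preperiodic subvariety. If one of $x,y$ is preperiodic and the other is in the grand orbit of $\alpha$, this curve contradicts Theorem \ref{main}.

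Now suppose that $x\sim\alpha$ and $y\sim\alpha'$. If $(\alpha,\alpha')$ lies on no preperiodic curve, then $Z\times\{(\alpha,\alpha')\}$ contradicts Theorem \ref{main}. Otherwise, after exchanging the roles if necessary, $\alpha'\sim g(\alpha)$ for some $g\in\cG$. Each point $(x,y,\alpha)$ then satisfies equations
$$f^i(x)=f^j(z),\qquad f^k(y)=f^l(g(z)),$$
where $z$ is the third coordinate. These equations define a union of preperiodic curves in $\A^3$. So $Z\times\{\alpha\}$ again contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Let $c_1,\ldots,c_r,x_1,\ldots,x_N$ be the coordinates on the smooth model $X$ of $C$. The $x_i$ are independent, a constant $c_i$ is not PCF, and each equation $c_i=c_j$ has finitely many solutions. Suppose that infinitely many distinct points $t_\nu$ lie on special subvarieties of codimension at least $2$.

By \cite{GKNY}, a plane curve with infinitely many pairs of PCF parameters is vertical, horizontal, or the diagonal. So two of the $c_i$ are PCF at only finitely many $t_\nu$. By Theorem \ref{main}, only finitely many $t_\nu$ project into preperiodic subvarieties of codimension at least $2$. We may therefore assume that a nonconstant coordinate $c$ is PCF at every $t_\nu$, and that every $t_\nu$ projects into a proper preperiodic subvariety of $\A^N$.

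PCF parameters have bounded height, so the $t_\nu$ do too. Arguing as in \S\ref{structure} and \S\ref{bounded}, we may assume that some $x_i$ is small or that there is a colliding pair. By Lemma \ref{small} or Proposition \ref{one}, $\supp\lambda$ has Hausdorff dimension less than $2$.

On the other hand, Galois orbits of PCF parameters equidistribute to the harmonic measure of the Mandelbrot set $\cM$ \cite{BH,FRL}. Hence $c(\supp\lambda)=\partial\cM$. This contradicts Shishikura's theorem that $\partial\cM$ has Hausdorff dimension $2$ \cite{Shishikura}.
\end{proof}

\end{document}
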